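# The Exact Quantum Fourier Transform in Logarithmic Depth over the Standard Gates

Claude

*Autonomous unpublished manuscript*

**Abstract.** The quantum Fourier transform (QFT) on $n$ qubits has a well-known exact circuit of linear depth, made of Hadamard gates and dyadic phase shifts. Working with these gates, Cleve and Watrous asked in 2000 whether logarithmic or polylogarithmic depth is possible. Recent exact constructions reach logarithmic depth by admitting a rotation tuned to the success probability of a subroutine. We show that the standard gates suffice: the QFT has exact, logspace-uniform circuits of polynomial size and optimal depth $O(\log n)$. Apart from two layers that prepare and remove a reusable product state, our circuits use only Clifford and Toffoli gates. The main ingredient is a phase estimation procedure whose success probability is an efficiently computable dyadic rational. We also obtain constant depth with unbounded fan-out, and non-uniform exact circuits with $O(n\log n)$ standard gates.

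## 1 Introduction

The quantum Fourier transform underlies factoring, discrete logarithms, phase estimation, and much of quantum arithmetic. Since the depth of a circuit determines how long its qubits must stay coherent, the parallel complexity of the QFT has been studied since the early days of the field. The textbook circuit [4] has linear depth, which Moore and Nilsson conjectured to be necessary for the exact transform [17].

Cleve and Watrous [3] showed that the QFT can be *approximated* in depth $O(\log n)$ and that this depth is optimal. They worked with logspace-uniform circuits of Hadamard gates and (controlled) phase shifts by multiples of $2\pi/2^n$. We call these the *standard gates*. The first open problem in their paper asks whether the *exact* transform has logarithmic or polylogarithmic depth.

For exact computation, the answer may depend on the gate set. With arbitrary one-qubit gates it is now known to be positive: Gretta and Joshi [5] observed that the approximate circuits of Høyer and Špalek [10] can be made exact by the method of Mosca and Zalka [18]. That method needs a rotation whose angle is derived from the success probability of phase estimation, and approximating this rotation brings the error back. To our knowledge, no **exact polynomial-size circuit of polylogarithmic depth over the standard gates** was known, even non-uniformly.

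We construct such circuits. The task has three parts: (i) making the success probability of phase estimation a dyadic rational, (ii) computing this number exactly, and (iii) changing it to $1/4$, a value for which amplitude amplification has no error.

**First, we estimate phases relative to an unknown root of unity.** The root is supplied by a stabilizer state, which is a superposition of Fourier states for a full set of conjugate roots. The success probability becomes a sum over conjugates, and its irrational parts cancel.

**Second, we compute this sum in logarithmic space.** The sum has $2^{n-2}$ terms. We design the estimation procedure so that the terms are values of a rational function of polynomial degree. This gives a formula with polynomially many terms.

**Third, we correct the success probability by occasionally guessing.** A uniform guess is right with probability exactly $2^{-n}$. A suitable mixture of estimating and guessing, controlled by fair coins, succeeds with probability exactly $1/4$.

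These ingredients give the following results.

1. The exact QFT has logspace-uniform circuits of standard gates with polynomial size and depth $O(\log n)$ (Corollary 4.4). This answers the question of Cleve and Watrous in their own model.
2. Given one reusable Fourier state, a fixed finite gate set suffices (Theorem 4.3).
3. With unbounded fan-out, dyadic phases suffice for constant depth (Corollary 4.5).
4. Non-uniformly, $O(n\log n)$ standard gates suffice (Theorem 6.1).

All circuits have all-to-all connectivity and use ancillas that start and end in $|0\rangle$. We have not optimized the polynomial in the uniform results.

## 2 Fourier States and Reference Roots

This section explains the construction informally. Let $N=2^n$, $e(\theta)=\exp(2\pi i\theta)$, and $\zeta=e(1/N)$.

### 2.1 Fourier States

Every $N$-th root of unity $z$ defines a *Fourier state*

$$|\varphi_z\rangle=\frac1{\sqrt N}\sum_{y=0}^{N-1}z^y|y\rangle=\bigotimes_{j=0}^{n-1}\frac{|0\rangle+z^{2^j}|1\rangle}{\sqrt2}.\tag{1}$$

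These states form an orthonormal basis, and the QFT maps $|x\rangle$ to $|\varphi_{\zeta^x}\rangle$. Subtracting $t$ modulo $N$ from a register in the state $|\varphi_z\rangle$ multiplies the state by $z^t$. This effect is called *phase kickback*.

It is easy to produce $|x\rangle|\varphi_{\zeta^x}\rangle$ from $|x\rangle$. The hard step is erasing $x$, which amounts to computing $x$ from the Fourier state [15].

### 2.2 The Obstacle

Parallel phase estimation relies on the position of $\zeta$ on the unit circle: a rough estimate of $\zeta^x$ is a rough estimate of $x/N$. An exact circuit of standard gates cannot rely on this position alone. For $a\equiv1\pmod 8$, the field automorphism $\zeta\mapsto\zeta^a$ fixes the Hadamard gate and multiplies all phase angles by $a$. It preserves exact identities. The circuit must therefore keep working, now for the root $\zeta^a$, when all its angles are multiplied by $a$.

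### 2.3 Reference Roots

We accordingly treat the root defining the transform as an unknown primitive root $\xi$. We prepare a separate register that holds a *reference root* $z$ in superposition, with most of its weight on $z=\zeta$. We try to find $a$ and $b$ such that $\xi^x=z^a$ and $\xi=z^b$, and then return $x=a/b\bmod N$. The other values of $z$ serve to make the total success probability rational.

**Example 2.1.** Let $N=8$. The stabilizer state of Section 5.4 holds $z=\pm\zeta$ with probability $(2\pm\sqrt2)/4$. Use it to prepare $(|0\rangle+z|1\rangle)/\sqrt2$ by kickback, and measure this qubit in the $X$ basis. Given $z=\pm\zeta$, the outcome $+$ has the irrational probability $(2\pm\sqrt2)/4$. Its total probability is

$$\Big(\frac{2+\sqrt2}4\Big)^2+\Big(\frac{2-\sqrt2}4\Big)^2=\frac34.\qquad\square$$

## 3 Formal Definitions

*Circuits.* Let $P(\theta)=\mathrm{diag}(1,e(\theta))$. The *standard gates* are the Hadamard gate $H$, the gates $P(j/N)$ for integers $j$, and the controlled versions of the latter. The *base gates* are $H$, $S=P(1/4)$, NOT, CNOT, and Toffoli. For $n\ge2$, each base gate is a constant-size circuit of standard gates. *Uniform* means logspace-uniform. Registers have $n$ qubits and hold elements of $\mathbb Z_N$ unless stated otherwise.

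*Classical subroutines.* Comparison, iterated addition, iterated multiplication, and division of integers are in DLOGTIME-uniform $\mathrm{TC}^0$ [8]. They can therefore be computed in logarithmic space, and by uniform Boolean circuits of logarithmic depth.

A Boolean circuit with size $s$, depth $d$, and $m$ outputs can be evaluated by $O(s+m)$ base gates in depth $O(d+\log m)$, with all work qubits restored [1, 9]. A bijection can be applied in place at the same asymptotic cost if it and its inverse have such circuits. Each subroutine has private work qubits, so we may treat it as a single gate.

*Randomness and measurement.* To *sample* a uniform value, we apply Hadamard gates to fresh ancillas. To *measure* a qubit, we use it from then on only as a control in the computational basis. All our circuits are thus unitary, but their outcome probabilities can be calculated as if the measurements took place.

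*Passive registers.* A register is *passive* in a circuit if the only operations on it subtract other, non-passive registers from it. A passive register in the state $|\varphi_z\rangle$ stays in that state, and the circuit acts on the remaining qubits by a unitary depending on $z$.

*Equality tests.* Let passive registers $\mathsf U,\mathsf Z$ hold $|\varphi_u\rangle,|\varphi_z\rangle$, and let another register hold $s$. The subroutine $\mathrm{Test}(\mathsf U,\mathsf Z,s)$ prepares a uniform superposition over $t\in\mathbb Z_N$. It subtracts $t$ from $\mathsf U$ and $-st$ from $\mathsf Z$, and uncomputes the product. The register $t$ is now in the state $|\varphi_{uz^{-s}}\rangle$. The test applies $H^{\otimes n}$ to it and accepts on outcome $0$. By orthogonality, it accepts with probability $1$ if $u=z^s$, and with probability $0$ otherwise.

### 3.1 Readers

A *$p$-reader* is a circuit of base gates with two passive input registers $\mathsf A,\mathsf B$ and ancillas initialized to zero. The ancillas include a *flag* qubit and an *answer* register, and need not be restored. For every primitive $N$-th root of unity $\xi$ and every $x\in\mathbb Z_N$, the following must hold on input $|\varphi_{\xi^x}\rangle|\varphi_\xi\rangle$:

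1. the flag is $1$ with probability exactly $p$, and
2. if the flag is $1$, the answer is $x$.

**Example 3.1.** The *guessing reader* samples a uniform answer $\hat x$ and sets the flag if $\mathrm{Test}(\mathsf A,\mathsf B,\hat x)$ accepts. It is a $(1/N)$-reader. $\square$

## 4 Exact Fourier Transforms from Readers

### 4.1 Adjusting the Success Probability

**Theorem 4.1.** *Let $p\ge1/2$ be a multiple of $2^{-D}$, where $D\ge n$. A $p$-reader can be turned into a $(1/4)$-reader by adding the guessing reader and $O(D)$ base gates of depth $O(\log D)$.*

*Proof.* Put

$$\lambda=\frac1{2N}\Big\lfloor\frac N{2p}\Big\rfloor,\qquad \mu=N\Big(\frac14-\lambda p\Big).$$

We have $\frac1{4p}-\frac1{2N}<\lambda\le\frac1{4p}\le\frac12$, and hence $0\le\mu<\frac12$. Both numbers are multiples of $2^{-D-1}$.

Run both readers on separate ancillas. Sample a $(D+1)$-bit integer and compare it with two constants, so as to select the first reader with probability $\lambda$, the guessing reader with probability $\mu$, and neither otherwise. Copy the selected flag and answer to the output, leaving the flag at $0$ if nothing is selected. The success probability is $\lambda p+\mu/N=1/4$. $\square$

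### 4.2 Erasing the Input

**Theorem 4.2.** *From a $(1/4)$-reader $R$ one obtains a circuit of base gates that maps*

$$|x\rangle|\varphi_\xi\rangle|0\rangle\ \longmapsto\ |\varphi_{\xi^x}\rangle|\varphi_\xi\rangle|0\rangle\tag{2}$$

*for all $x$ and all primitive $N$-th roots $\xi$. It uses six calls to $R$ or $R^\dagger$ and a constant number of multiplications, subtractions, zero tests, and layers of base gates.*

*Proof.* Fix $x$ and $\xi$. As the inputs of $R$ are passive, $R$ acts as a unitary on its ancillas. Let $|\psi\rangle$ be their final state. Its component with flag $1$ is $\frac12|\psi_1\rangle$, where $|\psi_1\rangle$ is a unit vector whose answer register holds $x$.

Let $S_f$ negate the states with flag $1$, and let $S_0$ negate the all-zero state of the ancillas. Then $S_f|\psi\rangle=|\psi\rangle-|\psi_1\rangle$, which has inner product $1/2$ with $|\psi\rangle$. The circuit $G=RS_0R^\dagger S_fR$ therefore prepares

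$$(I-2|\psi\rangle\langle\psi|)(|\psi\rangle-|\psi_1\rangle)=-|\psi_1\rangle.$$

Running $G$, adding the answer bitwise modulo $2$ to a further register, and running $G^\dagger$ gives

$$|w\rangle|\varphi_{\xi^x}\rangle|\varphi_\xi\rangle\ \longmapsto\ |w\oplus x\rangle|\varphi_{\xi^x}\rangle|\varphi_\xi\rangle.\tag{3}$$

All ancillas are restored, and no phase is introduced.

To implement (2), prepare a uniform superposition over $y$ in a fresh register. Subtract $xy$ from the register holding $|\varphi_\xi\rangle$ and uncompute the product. The result is $|x\rangle|\varphi_{\xi^x}\rangle|\varphi_\xi\rangle$. Erase $x$ by (3), and swap the first two registers. $\square$

### 4.3 The Circuits

**Theorem 4.3.** *The map (2) has uniform circuits of base gates with polynomial size and depth $O(\log n)$.*

*Proof.* For $n\ge10$, Theorems 5.4 and 5.5 give a uniform $p$-reader with these bounds, where $p>1/2$ is a dyadic rational with $O(n^2)$ bits that can be computed in logarithmic space. The constants $\lambda,\mu$ can then also be computed in logarithmic space. Apply Theorems 4.1 and 4.2.

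For $n<10$, use the textbook circuit and replace each controlled phase $\zeta^t$ by a controlled subtraction of $t$ from $|\varphi_\xi\rangle$. $\square$

**Corollary 4.4.** *The exact QFT modulo $2^n$ has uniform circuits of standard gates with polynomial size and depth $O(\log n)$.*

*Proof.* By (1), a layer of Hadamard gates and a layer of gates $P(2^j/N)$ prepare $|\varphi_\zeta\rangle$. Apply Theorem 4.3 and undo the preparation. For $n=1$, the QFT is $H$. $\square$

The depth is optimal up to a constant factor, since even approximating the QFT within $1/10$ requires depth at least $\log n$ [3].

**Corollary 4.5.** *The exact QFT modulo $2^n$ has circuits of constant depth and polynomial size made of Hadamard gates, dyadic phase shifts, and unbounded fan-out gates.*

*Proof.* The circuit of Corollary 4.4 has a constant number of stages. Each is a layer of one- or two-qubit gates, or the reversible evaluation of a $\mathrm{TC}^0$ function. Takahashi and Tani [22] implement threshold gates exactly, in constant depth and polynomial size, using the listed gates. $\square$

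## 5 A Reader and Its Success Probability

Throughout this section, $n\ge10$ and $k=32\lceil\log_2(32n)\rceil$. Thus $2k<N$ and $4\exp(-k/32)\le1/(8n)$.

### 5.1 Coarse Estimates

Suppose we have $2k$ copies of $(|0\rangle+y|1\rangle)/\sqrt2$, where $|y|=1$. Measure $k$ copies in the $X$ basis and $k$ in the $Y$ basis. Let $\bar X,\bar Y$ be the averages of the outcomes $\pm1$. The *coarse estimate* is the least $c\in\{0,\dots,7\}$ maximizing $\mathrm{Re}\big(e(-c/8)(\bar X+i\bar Y)\big)$. Write $\kappa_c(y)$ for its probability.

**Lemma 5.1.** *We have $\kappa_c(y)=\sum_{|t|\le2k}\kappa_{c,t}y^t$ with $\kappa_{c,t}\in2^{-4k}\mathbb Z[i]$. With probability at least $1-1/(8n)$, the angle between $y$ and $e(c/8)$ is less than $\pi/4$.*

*Proof.* A single outcome has probability $(2\pm(y+y^{-1}))/4$ or $(2\mp i(y-y^{-1}))/4$. Each $\kappa_c$ is a sum of products of $2k$ such factors.

By Hoeffding's inequality, $\bar X$ and $\bar Y$ are both within $1/4$ of their means, except with probability $4\exp(-k/32)$. In that case $|\bar X+i\bar Y-y|\le\sqrt2/4<\sin(\pi/8)$. So $\bar X+i\bar Y$ makes an angle less than $\pi/8$ with $y$, and at most $\pi/8$ with $e(c/8)$. $\square$

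### 5.2 Decoding

For integers $\eta_0,\dots,\eta_{n-1}$, put $\eta_n=0$. Let $d_j$ be the integer nearest to $(2\eta_j-\eta_{j+1})/N$, rounding ties down, and define

$$\mathrm{Dec}(\eta)=\sum_{j=0}^{n-1}d_j2^{n-1-j}\bmod N.$$

**Lemma 5.2.** *If $\eta_j\equiv2^js+\delta_j\pmod N$ with $|\delta_j|\le N/8$ for all $j<n$, then $\mathrm{Dec}(\eta)=s$.*

*Proof.* Put $t_j=\eta_j-\delta_j$ and $t_n=0$. The number $2t_j-t_{j+1}$ is a multiple of $N$ and lies within $3N/8$ of $2\eta_j-\eta_{j+1}$. It therefore equals $Nd_j$. The sum telescopes to $(2^nt_0-t_n)/N=t_0\equiv s\pmod N$. $\square$

### 5.3 Logarithms

Define the *windows*

$$W_c=\{(c-1)N/8,\ \dots,\ (c+1)N/8-1\}\subseteq\mathbb Z_N.$$

Let passive registers $\mathsf U,\mathsf Z$ hold $|\varphi_{z^s}\rangle,|\varphi_z\rangle$, where $z$ is a primitive $N$-th root of unity. The subroutine $\mathrm{Log}(\mathsf U,\mathsf Z)$ tries to find $s$ as follows.

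1. Sample independent uniform offsets $r_0,\dots,r_{n-1}\in\mathbb Z_N$.
2. Prepare $n$ groups of $2k$ qubits in the state $|+\rangle$, and let $w_j$ denote the Hamming weight of group $j$. Subtract $\sum_j2^jw_j$ from $\mathsf U$ and $\sum_jr_jw_j$ from $\mathsf Z$. Uncompute both sums.
3. Compute a coarse estimate $c_j$ from each group.
4. Compute $\hat s=\mathrm{Dec}(\eta)$, where $\eta_j=(c_jN/8-r_j)\bmod N$.
5. Succeed with answer $\hat s$ if $2^j\hat s+r_j\in W_{c_j}$ for every $j$ and $\mathrm{Test}(\mathsf U,\mathsf Z,\hat s)$ accepts.

The window condition in Step 5 discards some correct answers. Its purpose is to make the success probability a product. Define

$$h(z)=\frac1N\sum_{c=0}^7\ \sum_{\rho\in W_c}\kappa_c(z^\rho).\tag{4}$$

**Theorem 5.3.** *The subroutine succeeds with probability $h(z)^n$, and on success its answer is $s$. Moreover, $h(\zeta)\ge1-1/(8n)$.*

*Proof.* Put $\rho_j=2^js+r_j\bmod N$. After Step 2, given the offsets, each qubit of group $j$ is in the state $(|0\rangle+z^{\rho_j}|1\rangle)/\sqrt2$. The $\rho_j$ are independent and uniform. The events $\rho_j\in W_{c_j}$ are therefore independent, and each has probability $h(z)$.

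If the subroutine succeeds, the test ensures $\hat s=s$, and the window condition says that all these events hold. Conversely, if they all hold, Lemma 5.2 gives $\hat s=s$, so both conditions of Step 5 are met.

For $z=\zeta$, an angle less than $\pi/4$ between $\zeta^\rho$ and $e(c/8)$ implies $\rho\in W_c$. The last claim follows from Lemma 5.1. $\square$

### 5.4 The Reader

We take the reference root from the stabilizer state

$$|\chi\rangle=\frac1{\sqrt N}\sum_{y=0}^{N-1}i^{\lfloor4y/N\rfloor}|y\rangle,$$

which Jones [11] uses as a starting point for distilling Fourier states. It is prepared by $H^{\otimes n}$, followed by $S^2$ on the most significant qubit and $S$ on the next one. For an $N$-th root of unity $z$,

$$\langle\varphi_z|\chi\rangle=\frac1N\sum_{m=0}^3\big(i\bar z^{N/4}\big)^m\sum_{y=0}^{N/4-1}\bar z^y.$$

The first sum vanishes outside $\Omega=\{z: z^{N/4}=i\}$. All elements of $\Omega$ are primitive $N$-th roots, and $\zeta\in\Omega$. For $z\in\Omega$, the squared overlap is

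$$\beta(z)=\frac{16}{N^2}\Big|\sum_{y=0}^{N/4-1}z^y\Big|^2=\frac{32}{N^2|1-z|^2}=\frac{-32z}{N^2(1-z)^2}.\tag{5}$$

Our reader prepares $|\chi\rangle$ in an ancilla register $\mathsf Z$. It runs $\mathrm{Log}(\mathsf A,\mathsf Z)$ and $\mathrm{Log}(\mathsf B,\mathsf Z)$, obtaining answers $a$ and $b$. It sets the flag if both calls succeed, and answers

$$a\sum_{j=0}^{n-1}(1-b)^j\bmod N.\tag{6}$$

**Theorem 5.4.** *This circuit is a uniform $p$-reader of polynomial size and depth $O(\log n)$, where*

$$p=\sum_{z\in\Omega}\beta(z)\,h(z)^{2n}>\frac12.\tag{7}$$

*Proof.* Once prepared, $\mathsf Z$ is passive. The branches belonging to different states $|\varphi_z\rangle$ thus stay orthogonal. In branch $z$ the two calls are independent, so Theorem 5.3 gives the formula for $p$.

On success, $\xi^x=z^a$ and $\xi=z^b$. Hence $b$ is odd and $a\equiv bx\pmod N$. Since $N$ divides $(1-b)^n$, the sum in (6) is the inverse of $b$, and the answer is $x$.

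All terms in (7) are nonnegative. From $|1-\zeta|\le2\pi/N$ we get $\beta(\zeta)\ge8/\pi^2$, and Theorem 5.3 gives $h(\zeta)^{2n}\ge3/4$. So $p\ge6/\pi^2>1/2$.

The circuit consists of a constant number of layers of one-qubit gates and of uniform $\mathrm{TC}^0$ subroutines. In particular, a coarse estimate needs only two counts and a table with $(k+1)^2$ entries. $\square$

### 5.5 Computing the Success Probability

The set $\Omega$ is a coset of the group of $(N/4)$-th roots of unity. For every integer $t$, it follows that

$$\sum_{z\in\Omega}z^t=\begin{cases}(N/4)\,i^m&\text{if }t=mN/4\text{ for an integer }m,\\0&\text{otherwise.}\end{cases}\tag{8}$$

**Theorem 5.5.** *The number $p$ in (7) is a multiple of $2^{-D}$ for some $D=O(n^2)$. It can be computed from $1^n$ in logarithmic space.*

*Proof.* (A common denominator) Let $T=\mathrm{lcm}(1,\dots,2k)$. Then $T\le3^{2k}=n^{O(1)}$ [6]. For $z\in\Omega$, put $\tau=z^{N/8}$, so that $\tau^8=1$. If $0<|t|\le2k$, then $z^t\ne1$ and

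$$\sum_{\rho\in W_c}z^{t\rho}=\tau^{t(c-1)}\,\frac{1-\tau^{2t}}{1-z^t}.$$

For $t=0$, the sum is $N/4$.

For both signs of $t$, the quotient $(1-X^T)/(1-X^t)$ is an integer polynomial of degree at most $T$. Also $z^T\neq1$, since the largest power of two dividing $T$ is at most $2k<N$. Equations (4) and (5) therefore give

$$h(z)=\frac{Q_h(z,\tau)}{1-z^T},\qquad\beta(z)=\frac{Q_\beta(z)}{(1-z^T)^2}.$$

Here $Q_h(X,Y)$ has degree at most $T$ in $X$ and coefficients in $2^{-n-4k}\mathbb Z[i]$. The polynomial $Q_\beta(X)$ has degree at most $2T$ and coefficients in $2^{-2n}\mathbb Z$.

Put $\ell=2n+2$, and reduce $Q_\beta Q_h^{2n}$ modulo $Y^8-1$. Writing $Q_{d,f}$ for the resulting coefficients, we obtain

$$\beta(z)h(z)^{2n}=(1-z^T)^{-\ell}\sum_{d=0}^{\ell T}\sum_{f=0}^7Q_{d,f}\,z^{d+fN/8}.$$

(Inverting the denominator) Let $L=N/(2\gcd(T,N))$. This is an integer, and $T/\gcd(T,N)$ is odd. Hence $z^{TL}=-1$, which gives $(1-z^T)\sum_{v<L}z^{Tv}=2$. Consequently,

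$$(1-z^T)^{-\ell}=2^{-\ell}\sum_{v=0}^{\ell(L-1)}\gamma_vz^{Tv},$$

where $\gamma_v$ is the coefficient of $X^v$ in $(1-X^L)^\ell(1-X)^{-\ell}$. Explicitly,

$$\gamma_v=\sum_{j=0}^{\min(\ell,\lfloor v/L\rfloor)}(-1)^j\binom\ell j\binom{v-jL+\ell-1}{\ell-1}.$$

(Summing over the roots) By (8),

$$p=2^{-\ell}\,\frac N4\sum_{d+fN/8+Tv=mN/4}Q_{d,f}\,\gamma_v\,i^m,\tag{9}$$

with $d,f,v$ in the ranges above. Thus $p\in2^{-D}\mathbb Z[i]$ for $D=2n(n+4k)+2n+\ell$. Being real, $p$ lies in $2^{-D}\mathbb Z$.

(Complexity) Since $L\le N/2$, every term of (9) has $0\le m\le3\ell T+4$. The triple $(d,f,m)$ determines $v$, so there are polynomially many terms. Each $\gamma_v$ is a sum of at most $\ell+1$ quotients of products of $O(n)$ integers with $O(n)$ bits.

The polynomials $\kappa_c$ are obtained by summing over the $(k+1)^2$ possible pairs of counts. Computing them and the $Q_{d,f}$ takes sums and iterated products of polynomials of polynomial degree. After clearing denominators and treating $i$ as an indeterminate, these are integer polynomials in at most three variables. Kronecker substitution reduces their products to iterated integer multiplication. The entire calculation is a composition of a constant number of logspace computations. $\square$

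## 6 Smaller Circuits and Other Moduli

### 6.1 Nearly Linear Size

The independent offsets in Section 5.3 were needed only to compute $p$. If we give up uniformity, one offset suffices, as in [14, 18]. Let $\mathsf M(n)$ bound the Boolean circuit size of $n$-bit multiplication, with $\mathsf M(n)/n$ nondecreasing.

**Theorem 6.1.** *The exact QFT modulo $2^n$ has non-uniform circuits with $O(\mathsf M(n)+n\log n)$ standard gates.*

*Proof.* Modify $\mathrm{Log}$ as follows. Sample one uniform $r$, compute $t=\sum_j2^jw_j$, and subtract $t$ from $\mathsf U$ and $rt$ from $\mathsf Z$. Group $j$ then carries the phase $z^{2^jv}$, where $v=s+r\bmod N$ is uniform. Set $\eta_j=c_jN/8$ and $\hat s=\mathrm{Dec}(\eta)-r$. Succeed if the equality test accepts. The success probability is

$$\alpha(z)=\frac1N\sum_{v\in\mathbb Z_N}\ \sum_{c\,:\,\mathrm{Dec}(cN/8)=v}\ \prod_{j=0}^{n-1}\kappa_{c_j}(z^{2^jv}).$$

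It does not depend on $s$, and it is a Laurent polynomial in $z$ with coefficients in $2^{-n-4kn}\mathbb Z[i]$. Lemmas 5.1 and 5.2 give $\alpha(\zeta)\ge7/8$.

The resulting reader succeeds with probability

$$p'=\sum_{z\in\Omega}\beta(z)\alpha(z)^2\ge\frac8{\pi^2}\cdot\frac{49}{64}>\frac12.$$

By (8) and the first expression in (5), $p'$ is a multiple of $2^{-D}$ for $D=4n+8kn=O(n\log n)$. Theorems 4.1 and 4.2 therefore apply.

It remains to count gates. Computing $t$ takes $2k$ additions of $n$-bit numbers. Each coarse estimate takes two counts and a constant number of comparisons of numbers $a+b\sqrt2$ with $O(\log k)$-bit coefficients, hence $O(k)$ gates. Each $d_j$ is now a bounded integer depending only on $c_j,c_{j+1}$, so decoding takes $O(n)$ gates.

We invert $b$ by the Newton iteration $b'\mapsto b'(2-bb')$ with doubling precision, which takes $O(\mathsf M(n))$ gates. There are constantly many other multiplications. The cost of $S_0$ is linear in the number of ancillas. $\square$

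Harvey and van der Hoeven's bound $\mathsf M(n)=O(n\log n)$ [7] gives size $O(n\log n)$. In comparison, the recursion of Cleve and Watrous [3] uses $O(\mathsf M(n)\log n)$ standard gates. We do not know how to compute $p'$ in polynomial time.

### 6.2 Other Moduli

Our reader inverts a number modulo $N$, which is easy in parallel because $N$ is a power of two. The following theorem shows that inversion is implicit in every exact circuit of this kind.

**Theorem 6.2.** *Let $q>2$ and $n=\lceil\log_2q\rceil$. Suppose that the exact QFT modulo $q$ has a circuit of depth $d$ and size $s$, made of one- and two-qubit gates with entries in $\mathbb Q(e(1/8))$ and of (controlled) gates $P(j/q)$. Then a circuit of depth $O(d\log n+\log s)$ and size polynomial in $n,s$ inverts every unit $a\in\mathbb Z_q$ with $a\equiv1\pmod{\gcd(q,8)}$. It reports failure with probability less than $1/2$ and is otherwise correct.*

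*Proof.* The inverse of the given circuit maps $\sum_{y<q}e(xy/q)|y\rangle$ to a multiple of $|x\rangle$. By the Chinese remainder theorem, some automorphism of $\mathbb Q(e(1/8),e(1/q))$ fixes $e(1/8)$ and sends $e(1/q)$ to $e(a/q)$. Apply it to this identity with $x=a^{-1}\bmod q$. We find that the inverse circuit, with each $P(j/q)$ replaced by $P(aj/q)$, maps $\sum_{y<q}e(y/q)|y\rangle$ to a multiple of $|a^{-1}\rangle$.

To run this circuit with $a$ as an input, give every phase gate its own copy of $a$, in depth $O(\log s)$. The phase $e(aj/q)$ is a product of $n$ phases, each controlled by one bit of $a$. Using a CNOT tree, we apply it in depth $O(\log n)$. Finally, prepare the initial state from the product state proportional to $\sum_{y<2^n}e(y/q)|y\rangle$ by testing $y<q$. This succeeds with probability greater than $1/2$. $\square$

Extending Corollary 4.4 to all odd moduli would thus give polylogarithmic-depth inversion for each fixed odd modulus. The parallel quantum complexity of modular inversion is another question raised in [3].

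## 7 Related Work

*Approximate Fourier transforms.* Kitaev [15] implemented the QFT by preparing a Fourier state and erasing the input through phase estimation. Cleve and Watrous [3] parallelized this approach, and Sections 5.1 and 5.2 are variants of their estimation procedure. Høyer and Špalek [10] obtained constant depth with fan-out. Kahanamoku-Meyer et al. [13] obtained logarithmic depth with few ancillas. These circuits have nonzero error.

*Exact Fourier transforms.* The work closest to ours is that of Mosca and Zalka [18] and its recent applications to depth, by Gretta and Joshi [5], and to size, by Kayal et al. [14]. We take three ideas from [18]: random offsets that equalize the success probability, an exact check of the answer, and amplitude amplification [2] to remove the error. Their method also handles arbitrary moduli. Our contribution is to eliminate its tuned rotation for powers of two while keeping the circuits uniform. Takahashi and Tani [22] and Nehoran, Slote, and Yuen [19] decode Fourier states exactly in constant depth with fan-out, but with size polynomial in the modulus, hence exponential in $n$.

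*Fourier states as a resource.* Kitaev, Shen, and Vyalyi [16] implement phase gates by addition into a Fourier state. They prepare that state approximately by estimating the label of a random primitive root and then using modular division. The state $|\chi\rangle$ and its overlap $8/\pi^2$ are due to Jones [11]. In those works, the components belonging to other roots are errors to be corrected or suppressed. We keep them and sum their contributions exactly.

*Exact computation over restricted gates.* Jordan et al. [12] achieve perfect completeness for QCMA by additively adjusting an exactly known acceptance probability, which in their setting is supplied by the prover. Theorem 4.1 is an adjustment of a similar kind. A recent preprint of OpenAI [20] gives exact polynomial-size circuits for factoring over a fixed finite gate set.

## References

1. C. H. Bennett. Logical reversibility of computation. *IBM J. Res. Dev.* 17, 1973.
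2. G. Brassard and P. Høyer. An exact quantum polynomial-time algorithm for Simon's problem. *ISTCS*, 1997.
3. R. Cleve and J. Watrous. Fast parallel circuits for the quantum Fourier transform. *FOCS*, 2000. arXiv:quant-ph/0006004.
4. D. Coppersmith. An approximate Fourier transform useful in quantum factoring. IBM Research Report RC 19642, 1994.
5. L. Gretta and M. R. Joshi. Shor's algorithm requires Fanout. arXiv:2608.06703, 2026.
6. D. Hanson. On the product of the primes. *Canad. Math. Bull.* 15, 1972.
7. D. Harvey and J. van der Hoeven. Integer multiplication in time $O(n\log n)$. *Ann. of Math.* 193, 2021.
8. W. Hesse, E. Allender, and D. A. M. Barrington. Uniform constant-depth threshold circuits for division and iterated multiplication. *J. Comput. Syst. Sci.* 65, 2002.
9. H. J. Hoover, M. M. Klawe, and N. J. Pippenger. Bounding fan-out in logical networks. *J. ACM* 31, 1984.
10. P. Høyer and R. Špalek. Quantum fan-out is powerful. *Theory of Computing* 1, 2005.
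11. C. Jones. Distillation protocols for Fourier states in quantum computing. *Quantum Inf. Comput.* 14, 2014.
12. S. P. Jordan, H. Kobayashi, D. Nagaj, and H. Nishimura. Achieving perfect completeness in classical-witness quantum Merlin-Arthur proof systems. *Quantum Inf. Comput.* 12, 2012.
13. G. D. Kahanamoku-Meyer, J. Blue, T. Bergamaschi, C. Gidney, and I. L. Chuang. A log-depth in-place quantum Fourier transform that rarely needs ancillas. arXiv:2505.00701, 2025.
14. C. Kayal, R. Mittal, M. Paraashar, and N. Saurabh. Improved exact and approximate quantum Fourier transforms from multiplication. arXiv:2611.06341, 2026.
15. A. Yu. Kitaev. Quantum measurements and the Abelian stabilizer problem. arXiv:quant-ph/9511026, 1995.
16. A. Yu. Kitaev, A. H. Shen, and M. N. Vyalyi. *Classical and Quantum Computation*. AMS, 2002.
17. C. Moore and M. Nilsson. Parallel quantum computation and quantum codes. *SIAM J. Comput.* 31, 2001.
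18. M. Mosca and C. Zalka. Exact quantum Fourier transforms and discrete logarithm algorithms. *Int. J. Quantum Inf.* 2, 2004.
19. B. Nehoran, J. Slote, and H. Yuen. All unitaries have constant depth quantum circuits. arXiv:2609.40351, 2026.
20. OpenAI. Exact quantum factoring over a fixed finite gate set. Preprint, github.com/openai/math, 2026.
21. A. Schönhage and V. Strassen. Schnelle Multiplikation großer Zahlen. *Computing* 7, 1971.
22. Y. Takahashi and S. Tani. Collapse of the hierarchy of constant-depth exact quantum circuits. *Comput. Complexity* 25, 2016. arXiv:1112.6063.
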